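\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cont}{\mathfrak c}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Question}[Thm]{Question}
\numberwithin{equation}{section}

\title[On the Groups that Embed in $\beta\N$]{On the Groups that Embed
in the Stone--\v Cech Compactification of the Natural Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Assuming Martin's axiom, we determine which groups of cardinality less
than the continuum embed in the semigroup $(\beta\N,+)$. They are the
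groups that have homological dimension at most one modulo a trivial or
infinite cyclic central subgroup. In particular, $(\Q,+)$ embeds. The
condition is necessary in ZFC, for groups of any cardinality. This
extends Zelenyuk's theorem that the finite subgroups of $\beta\N$ are
trivial.
\end{abstract}
\maketitle

\section{Introduction}
Which groups occur as subgroups of $(\beta\N,+)$? Hindman and Pym showed
in 1984 that the maximal subgroups of the minimal ideal contain free
groups of rank $2^{\cont}$, where $\cont=2^{\aleph_0}$~\cite{HP}, and
Lisan found free groups that miss the minimal ideal~\cite{Lisan}. Since
the integers are central in $\beta\Z$, direct products of $\Z$ with free
groups occur too. In the other direction, Zelenyuk settled the finite
case of the problem by proving that every finite subgroup of $\beta\N$
is trivial~\cite{Zelenyuk}. An account of these results is given
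in~\cite[Chapter~7]{HS}. They leave a wide gap. As far as we know, the
literature does not decide even whether $\Q$ or $\Z^3$ embeds in
$\beta\N$, with or without the continuum hypothesis.

More is known about free profinite monoids. Rhodes and Steinberg proved
that their closed subgroups are projective~\cite{RS}, and Steinberg
proved that, in the finitely generated case, the maximal subgroup of the
minimal ideal is free profinite~\cite{Steinberg}. His method is to pose
an embedding problem for the subgroup, to lift a monomial representation
entry by entry to a larger wreath product, and to let the universal
property of the monoid produce a solution. We carry this method over to
$\beta\N$, where it yields a homological obstruction, and we prove that
under Martin's axiom there is no other obstruction below the continuum.

For a group $Q$ we write $\hd Q\leq 1$ if $Q$ has homological dimension
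at most one, that is, if $H_2(Q,M)=0$ for every $\Z Q$-module $M$. Every
locally free group has this property; see~\cite{KLL} for the converse
problem, on which nothing here depends. The main theorem is the following
classification.

\begin{Thm}\label{Theorem1}
Assume Martin's axiom. A group $G$ with $|G|<\cont$ embeds in
$(\beta\N,+)$ if and only if it has a central subgroup $Z$, either
trivial or infinite cyclic, such that $\hd G/Z\leq 1$.
\end{Thm}

In particular, this describes all countable subgroups of $\beta\N$ under
the continuum hypothesis. Half of the theorem needs neither the axiom nor
the bound on the cardinality.

\begin{Thm}\label{Theorem2}
Let $G$ be a subgroup of $(\beta\N,+)$ with identity $e$, and let
$Z=G\cap(\Z+e)$. Then $Z$ is a trivial or infinite cyclic central
subgroup of $G$, and $\hd G/Z\leq 1$.
\end{Thm}

Zelenyuk's theorem is the case in which $G$ is finite. For two familiar
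classes of groups the condition can be made explicit.

\begin{Cor}\label{explicit}
\begin{enumerate}
\item A finitely presented group embeds in $\beta\N$ if and only if it
is free or is the direct product of $\Z$ with a free group.
\item Every abelian subgroup of $\beta\N$ is torsion-free and has a
cyclic subgroup with quotient embeddable in $\Q$. Under Martin's axiom
every such abelian group embeds in $\beta\N$.
\end{enumerate}
\end{Cor}

Thus $\Z^3$, $\Q^2$, the Heisenberg group and the closed hyperbolic
surface groups never embed. Under Martin's axiom $\Q$, $\Z\times\Q$ and
all countable locally free groups do.

For countable $G$, our proof of Theorem~\ref{Theorem1} uses only that
the real line is not a union of fewer than $\cont$ meagre sets. We have
not been able to remove this hypothesis, nor to show that some hypothesis
is needed.

\begin{Question}
Does ZFC prove that $\Q$ embeds in $\beta\N$?
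\end{Question}

Both theorems rest on embedding problems with compact kernel. To prove
Theorem~\ref{Theorem2} we solve such problems by a wreath product
construction modelled on~\cite{RS,Steinberg}. The lifted entries must now
be locally constant. The way we arrange this is a variant of Zelenyuk's
construction of local homomorphisms~\cite{Zelenyuk,HS}, and is also
suggested by the generic hyperfiniteness theorem of Sullivan, Weiss and
Wright~\cite{SWW}. To prove Theorem~\ref{Theorem1} we shrink a semigroup
of ultrafilters, deciding one set at a time, as in constructions of
special idempotents~\cite{Hindman,Eisworth}. At each step we solve an
embedding problem coming from the maximal subgroup of a minimal ideal.
What remains is weakly mixing, and a Baire category argument applies.
This step adapts the $\tau$-topology of Furstenberg and Ellis and an
argument from the structure theory of minimal flows due to Ellis, Glasner
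and Shapiro~\cite{Furstenberg,EGS,Glasner}.

\section{Ultrafilters and compact extensions}\label{prelim}
We begin with the facts about ultrafilters that we need; see~\cite{HS}
for proofs. Let $G$ be a discrete group. The clopen subsets of the space
$\beta G$ of ultrafilters on $G$ are the sets
$\ov W=\{p\mid W\in p\}$ with $W\subseteq G$. The product
$pp'=\lim_{w\to p}\lim_{w'\to p'}ww'$ makes $\beta G$ a semigroup. All
right translations are continuous, as are left translations by elements
of $G$. If $S$ is a subsemigroup of $G$, then $\ov S$ is a copy of the
semigroup $\beta S$. If $S$ is central in $G$, then the elements of
$\ov S$ commute with those of $G$. A non-empty closed subsemigroup $T$ of
$\beta G$ has a minimal ideal. This ideal contains an idempotent $u$, and
$uTu$ is then a group.

If $G$ acts by homeomorphisms on a compact Hausdorff space $Y$, then
$py=\lim_{w\to p}wy$ defines an action of the semigroup $\beta G$ on $Y$
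which is continuous in $p$. Closed $G$-invariant sets are
$\beta G$-invariant. We let $G$ act on $2^G$ by $(wy)(g)=y(gw)$. If
$\chi$ is the characteristic function of $S\subseteq G$, then
\begin{equation}\label{membership}
S\in p\iff (p\chi)(1)=1.
\end{equation}

From now on we write the integers multiplicatively, as
$C=\langle t\rangle$. So $\beta\N$ is the closure of $\{t^n\mid n\geq1\}$
in $\beta C$. The set $\N^*=\bigcap_{k\geq 1}\ov{\{t^n\mid n\geq k\}}$ is
a subsemigroup of $\beta\N$, and $t\N^*=\N^*$. If $e\in\beta C$ is an
idempotent, then $s\mapsto se$ is a homomorphism from $C$ to the centre
of the maximal subgroup $G_e$ of $\beta C$ at $e$. It is injective,
because each homomorphism from $C$ to a finite group extends to
$\beta C$, and the extension kills $e$.

We use Martin's axiom in its topological form: in a non-empty compact
Hausdorff space with the countable chain condition, fewer than $\cont$
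dense open sets always have a common point. Any product of compact
metrizable spaces has the countable chain condition.
See~\cite[Chapter~II]{Kunen} for both statements.

The condition $\hd Q\leq1$ is equivalent to flatness of the augmentation
ideal of $\Z Q$. It passes to subgroups and to directed unions, and it
fails for $\Z^2$ and for non-trivial finite cyclic groups~\cite{Brown}.

By a \emph{compact extension} of $Q$ we mean an exact sequence of
abstract groups
\begin{equation}\label{extension}
1\longrightarrow K\longrightarrow E\overset{\alpha}{\longrightarrow}
Q\longrightarrow 1
\end{equation}
in which $K$ is a compact Hausdorff topological group, and conjugation by
each element of $E$ is continuous on $K$. The next proposition is an
analogue of Gruenberg's description of projective profinite
groups~\cite{Gruenberg}, and it is proved by a similar Frattini argument.

\begin{Prop}\label{splitting}
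A group $Q$ satisfies $\hd Q\leq 1$ if and only if every compact
extension of $Q$ splits.
\end{Prop}
\begin{proof}
Let $\T$ be the circle group. By Pontryagin duality, the compact abelian
groups on which $Q$ acts by continuous automorphisms are the groups
$\Hom(M,\T)$ with $M$ a $\Z Q$-module. Since $\T$ is divisible,
\[H^2(Q,\Hom(M,\T))\cong\Hom(H_2(Q,M),\T).\]
Hence $\hd Q\leq1$ if and only if every compact extension of $Q$ with
abelian kernel splits.

Suppose that this holds, and consider an arbitrary compact extension
\eqref{extension}. Call a subgroup of $E$ a supplement if it maps onto
$Q$ and meets $K$ in a closed subgroup. By compactness of $K$, the
intersection of a chain of supplements is a supplement. By Zorn's lemma
we may therefore assume that $E$ has no proper supplement, and we must
show that $K=1$. If $N\leq K$ is closed and normal in $E$, then $E/N$
also has no proper supplement. Taking $N=\ov{[K,K]}$ and using the
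abelian case, we see that $K$ has no non-trivial Hausdorff abelian
quotient.

Let $P$ be a closed subgroup of $K$ all of whose $E$-conjugates are
$K$-conjugates. Then its normalizer in $E$ is a supplement, and so $P$ is
normal. Apply this in $E/K^0$, where $K^0$ is the identity component of
$K$. It shows that the Sylow subgroups of the profinite group $K/K^0$ are
normal. So $K/K^0$ is pronilpotent, and having no non-trivial finite
abelian continuous quotient it is trivial. Thus $K$ is connected. The
maximal connected abelian subgroups of a compact connected group are
closed, are conjugate, and cover the group~\cite[Theorem~9.32]{HM}. By
the same observation they are normal in $K$. Hence $K$ is abelian, and so
$K=1$.
\end{proof}

\section{The proofs of Theorems~\ref{Theorem1} and~\ref{Theorem2}}
Each theorem will be reduced here to one lemma. The two lemmas are proved
in the remaining sections.

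\subsubsection*{Proof of Theorem~\ref{Theorem1}}
Necessity follows from Theorem~\ref{Theorem2}, which is proved
independently below. For sufficiency, replace $G$ by $C\times G$ if $Z$
is trivial. We may then assume that $C$ is a central subgroup of $G$ and
that $Q=G/C$ satisfies $\hd Q\leq 1$. Let $\pi\colon G\to Q$ be the
projection. Our aim is to split $\pi$ inside $\beta G$.

A \emph{graded semigroup} will mean a family $T=(T_q)_{q\in Q}$ of
non-empty closed sets $T_q\subseteq\ov{\pi\inv(q)}$ such that
$T_qT_r\subseteq T_{qr}$ for all $q,r\in Q$. Inclusions and intersections
of such families are taken componentwise. By compactness, the
intersection of a chain of graded semigroups is a graded semigroup. We
say that $T$ is \emph{$\kappa$-defined} if each $T_q$ is an intersection
of at most $\kappa$ clopen sets. The following lemma is proved in
Section~\ref{s:main}.

\begin{Lemma}\label{mainlemma}
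Assume Martin's axiom, and let $|G|\leq\kappa<\cont$. Let $T$ be a
$\kappa$-defined graded semigroup, let $q_0\in Q$ and let
$S\subseteq\pi\inv(q_0)$. Then there is a $\kappa$-defined graded
semigroup $T'\subseteq T$ such that $S$ belongs either to every member of
$T'_{q_0}$ or to none.
\end{Lemma}

We start from a graded semigroup chosen to make the final map injective.
If $U\subseteq 2^G$ is a non-empty cylinder and $k\geq1$, then
$\bigcup_{n\geq k}t^{-n}U$ is dense and open, since $t$ has infinite
order. There are at most $|G|$ such sets. So by Martin's axiom there is
$y\in 2^G$ such that $\{t^ny\mid n\geq k\}$ is dense for every $k$. By
compactness, $\N^*y=2^G$. An element of $G$ fixing $y$ fixes the dense
set $Cy$ pointwise, and hence is the identity. For $q\in Q$ choose
$g\in\pi\inv(q)$ and put
\[T^0_q=\{p\in g\N^*\mid py=y\}.\]
This set does not depend on the choice of $g$, and it is non-empty
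because $g\inv y\in\N^*y$. Since the elements of $\N^*$ commute with
those of $G$, the family $T^0$ is a graded semigroup. It is
$|G|$-defined, as the equation $py=y$ imposes one clopen condition for
each coordinate.

The fibres of $\pi$ are countable, so we can list all pairs $(q,S)$ with
$S\subseteq\pi\inv(q)$ in a sequence of length $\cont$. Define a
decreasing sequence $(T^\xi)_{\xi\leq\cont}$ as follows. Obtain
$T^{\xi+1}$ from $T^\xi$ by applying Lemma~\ref{mainlemma} to the
$\xi$th pair, and take intersections at limit ordinals. For $\xi<\cont$,
induction shows that $T^\xi$ is $(|G|+|\xi|)$-defined, so the lemma does
apply. Two members of $T^{\cont}_q$ contain the same subsets of
$\pi\inv(q)$ and are therefore equal. Write $T^{\cont}_q=\{\psi(q)\}$.
Then $\psi\colon Q\to\beta G$ is a homomorphism of semigroups.

Define $\varphi\colon G\to\N^*$ by $\varphi(g)=g\inv\psi(\pi(g))$. As
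$\varphi(g)$ commutes with the elements of $G$,
\[\varphi(g)\varphi(h)=h\inv\varphi(g)\psi(\pi(h))
=h\inv g\inv\psi(\pi(g))\psi(\pi(h))=\varphi(gh).\]
Moreover $\varphi(g)y=g\inv y$, and $y$ has trivial stabilizer. Hence
$\varphi$ embeds $G$ in $\beta\N$.\qed

\subsubsection*{Proof of Theorem~\ref{Theorem2}}
In multiplicative notation $Z=G\cap Ce$. By Section~\ref{prelim}, $Ce$ is
an infinite cyclic central subgroup of $G_e$. This gives the assertions
about $Z$, and shows that $G/Z$ embeds in $G_e/Ce$. Every group is the
directed union of its countable subgroups, so it is enough to prove that
$\hd Q\leq1$ for each countable subgroup $Q$ of $G_e/Ce$. The preimage of
$Q$ in $G_e$ is countable. The theorem therefore follows from
Proposition~\ref{splitting} and the next lemma, which is proved in
Section~\ref{s:lifting}.\qed

\begin{Lemma}\label{liftinglemma}
Let $G$ be a countable subgroup of $\beta C$ with identity $e$, and
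suppose that $Ce\subseteq G$. Then every compact extension of $G/Ce$
splits.
\end{Lemma}

\subsubsection*{Proof of Corollary~\ref{explicit}}
Let $G\leq\beta\N$ be finitely presented. Then so is $Q=G/Z$. The
augmentation ideal of $\Z Q$ is thus finitely presented and flat, and
hence projective. Finitely generated groups of cohomological dimension at
most one are free~\cite{Stallings}, so $Q$ is free and
$G\cong Z\times Q$. Conversely, $\N^*$ contains a free group $F$ of rank
two~\cite{HP}, say with identity $e$. Since $F$ has trivial centre,
$F\cap Ce=\{e\}$. Hence $CF\subseteq\N^*$ is isomorphic to $\Z\times F$,
and this group contains all the groups listed in~(1).

An abelian group $Q$ with $\hd Q\leq 1$ is torsion-free and does not
contain $\Z^2$, so it embeds in $\Q$. Conversely, subgroups of $\Q$ are
locally free. So (2) follows from the two theorems.\qed

\section{The proof of Lemma~\ref{liftinglemma}}\label{s:lifting}
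We take the shorter of the two proofs first. Let $Q=G/Ce$, let
$\pi\colon G\to Q$ be the projection, and fix a compact extension
\eqref{extension}. Give $G$ the topology induced from $\beta C$. Its
points are separated by clopen sets, and its right translations are
continuous.

Let $f\colon G\to E$ be any map with $\alpha f=\pi$, and put
\[c_x(y)=f(y)\inv f(yx)\qquad(x,y\in G).\]
Then $c_{xx'}(y)=c_x(y)c_{x'}(yx)$ and $\alpha(c_x(y))=\pi(x)$. In other
words, sending $x$ to the $G\times G$ monomial matrix with entry $c_x(y)$
in position $(y,yx)$ gives a representation of $G$ in the unrestricted
wreath product $E\wr G$. It lifts the representation in which all these
entries equal $\pi(x)$. We need a lift whose entries depend continuously
on the row.

\begin{Prop}\label{locallyconstant}
The map $f$ can be chosen so that $f(e)=1$ and every $c_x$ is locally
constant.
\end{Prop}
\begin{proof}
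Write $G=\{x_0,x_1,\ldots\}$. We construct locally constant maps
$d_n\colon G\to G$ and $f_n\colon G\to E$ with $\alpha f_n=\pi d_n$. The
maps $r_n(y)=y\,d_n(y)\inv$ are then continuous. Begin with the constant
maps $d_0=e$ and $f_0=1$.

Given $d_n$ and $f_n$, let $b=r_n(x_n)$. If $b=e$, put $d_{n+1}=d_n$ and
$f_{n+1}=f_n$. Otherwise choose a clopen set $V\subseteq G$ containing
$b$ but not $e$, and choose $\tilde b\in E$ with
$\alpha(\tilde b)=\pi(b)$. Define
\[(d_{n+1}(y),f_{n+1}(y))=
\begin{cases}
(b\,d_n(y),\ \tilde b f_n(y)) & \text{if } r_n(y)\in V,\\
(d_n(y),\ f_n(y)) & \text{otherwise.}
\end{cases}\]
These maps are locally constant, and $\alpha f_{n+1}=\pi d_{n+1}$. In the
first case $r_{n+1}(y)=r_n(y)b\inv$, and in the second
$r_{n+1}(y)=r_n(y)$. It follows that:
\begin{enumerate}
\item $r_{n+1}(x_n)=e$;
\item if $r_n(y)=e$, then $d_m(y)=y$ and $f_m(y)=f_n(y)$ for all
$m\geq n$;
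\item if $r_n(y)=r_n(y')$, then for all $m\geq n$ we have
$r_m(y)=r_m(y')$ and $f_m(y)\inv f_m(y')=f_n(y)\inv f_n(y')$.
\end{enumerate}
By (1) and (2) the sequence $f_n(y)$ is eventually constant. Let $f(y)$
be its final value. Then $\alpha f=\pi$ and $f(e)=1$.

Fix $x,y_0\in G$, and choose $n$ with $r_n(y_0)=r_n(y_0x)=e$. For all $y$
in some neighbourhood of $y_0$, the maps $d_n$ and $f_n$ take the same
values at $y$ as at $y_0$, and the same values at $yx$ as at $y_0x$. For
such $y$ we have $r_n(y)=yy_0\inv=r_n(yx)$. So (3) gives
\[c_x(y)=f_n(y)\inv f_n(yx)=f_n(y_0)\inv f_n(y_0x),\]
which does not depend on $y$.
\end{proof}

Fix such an $f$. For $s\in C$ we have $f(se)\in K$. By the universal
property of $\beta C$, the map $s\mapsto f(se)$ extends to a continuous
map $k\colon\beta C\to K$. We claim that
\[\sigma(g)=f(g)k(g)\inv\qquad(g\in G)\]
induces a splitting. Clearly $\alpha\sigma=\pi$.

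Let $g,h\in G$. For $s,s'\in C$ we have $f(ss'e)=f(s'e)\,c_{se}(s'e)$,
and all three terms lie in $K$. Let $s'$ tend to $h$. Then $ss'\to sh$ in
$\beta C$ and $s'e\to he=h$ in $G$. Since $c_{se}$ is locally constant,
we obtain
\begin{equation}\label{firstlimit}
k(sh)=k(h)\,c_{se}(h)=k(h)f(h)\inv f(sh).
\end{equation}
Now substitute $f(sh)=f(se)\,c_h(se)$ and let $s$ tend to $g$. Then
$sh\to gh$, and $c_h(se)=c_h(g)$ for all $s$ in some member of $g$. The
map $a\mapsto f(h)\inv a\,c_h(g)$ is a continuous self-map of $K$, since
it is conjugation by $f(h)$ followed by a translation of $K$. Therefore
\[k(gh)=k(h)f(h)\inv k(g)\,c_h(g)=k(h)f(h)\inv k(g)f(g)\inv f(gh).\]
This says that $\sigma(gh)\inv=\sigma(h)\inv\sigma(g)\inv$, so $\sigma$
is a homomorphism. Finally, \eqref{firstlimit} with $h=e$ says that
$\sigma(se)=\sigma(e)=1$ for all $s\in C$. Thus $\sigma$ factors through
a homomorphism $Q\to E$, which splits $\alpha$.\qed

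\section{The proof of Lemma~\ref{mainlemma}}\label{s:main}
We return to the notation of the proof of Theorem~\ref{Theorem1}. Thus
$\pi\colon G\to Q$ has kernel $C$, we have $\hd Q\leq1$, and $T$ is a
$\kappa$-defined graded semigroup. We first find a weakly mixing part of
$T$. Martin's axiom enters only after Proposition~\ref{mixing}.

Choose an idempotent $u$ in the minimal ideal of $T_1$. Put $E_q=uT_qu$
and $E=\bigcup_qE_q$. Then $E$ is a monoid with identity $u$, and $E_1$
is a group. If $g\in E_q$ and $h\in E_{q\inv}$, then $gh$ and $hg$ lie in
$E_1$, so $g$ is invertible. Hence $E$ is a group, and sending $E_q$ to
$q$ is an epimorphism $E\to Q$ with kernel $E_1$.

We equip $E$ with the $\tau$-topology. This topology is usually defined
when $u$ lies in the minimal ideal of $\beta G$, as
in~\cite[Chapter~IX]{Glasner}. Our $u$ need not lie there, so we give the
proofs. Let $L=(\beta G)u$, a compact space on which $E$ acts on the
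right by homeomorphisms. For $h\in E$ and $D\subseteq E$ put
\[\Delta_h=\{(x,xh)\mid x\in L\}=\beta G\cdot(u,h),\qquad
R_D=\ov{\bigcup_{d\in D}\Delta_d}\subseteq L\times L.\]
A bar always denotes closure in the usual topology. The set $R_D$ is
closed and invariant under the diagonal action of $G$, and hence under
that of $\beta G$. We may therefore define
\[\cl D=\{h\in E\mid (u,h)\in R_D\}
=\{h\in E\mid\Delta_h\subseteq R_D\}.\]

\begin{Prop}\label{tau}
The operator $\cl$ is the closure operator of a topology $\tau$ on $E$.
Translations and inversion are $\tau$-homeomorphisms. If
$D\subseteq E_1$ and $x\in\ov D$, then $ux\in E_1\cap\cl D$. The subspace
$E_1$ is $\tau$-compact, though not necessarily Hausdorff.
\end{Prop}
\begin{proof}
Clearly $\cl\emptyset=\emptyset$ and $D\subseteq\cl D$. The first
description of $\cl$ shows that it preserves finite unions. The second
shows that $R_{\cl D}=R_D$, so $\cl$ is idempotent. For $a,b\in E$, the
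homeomorphism $(x,x')\mapsto(xa\inv,x'b)$ of $L\times L$ takes each
$\Delta_h$ to $\Delta_{ahb}$. Exchanging the coordinates takes $\Delta_h$
to $\Delta_{h\inv}$. This proves the first two assertions.

Let $D\subseteq E_1$ and $x\in\ov D$. Then $x$ lies in the closed set
$T_1u$, so $ux\in E_1$. Also $(u,x)\in R_D$, and applying $u$ gives
$(u,ux)\in R_D$. Finally, let $(D_i)$ be a family of relatively
$\tau$-closed subsets of $E_1$ with the finite intersection property.
There is a point $x\in\bigcap_i\ov{D_i}$, and then $ux\in\bigcap_iD_i$.
\end{proof}

For a subgroup $H\leq E$ write $H_q=H\cap E_q$. The hypothesis on $Q$ is
used only in the next proposition.

\begin{Prop}\label{irreducible}
There is a subgroup $H\leq E$ mapping onto $Q$ such that $H_1$ is
$\tau$-closed in $E_1$, and every non-empty relatively $\tau$-open subset
of $H_1$ is $\tau$-dense in $H_1$.
\end{Prop}
\begin{proof}
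In this proof all topological terms refer to $\tau$. Consider the
subgroups $H\leq E$ that map onto $Q$ and for which $H_1$ is closed in
$E_1$. For such an $H$ and for $g\in E_q$, the set $g\inv H_q$ is a coset
of $H_1$ in $E_1$, so it is non-empty and closed in $E_1$. By compactness
this class of subgroups is closed under intersections of chains. Let $H$
be a minimal member, and put $A=H_1$. Then $A$ is compact.

Write $V^-$ for the closure in $A$ of a set $V\subseteq A$. Let $N$ be
the intersection of the sets $V^-$, as $V$ runs over the open
neighbourhoods of $u$ in $A$. Then $N$ is closed, and it is invariant
under inversion and under conjugation by $H$. If $V\subseteq A$ is open
and $a\in V$, then $N\subseteq(a\inv V)^-=a\inv V^-$. Hence
$VN\subseteq V^-$, and so $V^-N\subseteq V^-$ by continuity of right
translations. It follows that $NN\subseteq N$. Thus $N$ is a normal
subgroup of $H$.

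It also follows that, for open $V$, the interior and the complement of
$V^-$ are unions of cosets of $N$. If $a\in A\setminus N$, then for a
suitable $V$ these two open sets separate $u$ from $a$. So $A/N$ is a
compact Hausdorff space with a separately continuous group
multiplication. By Ellis's theorem~\cite{Ellis} it is a topological
group. Therefore
\[1\longrightarrow A/N\longrightarrow H/N\longrightarrow
Q\longrightarrow1\]
is a compact extension, and it splits by Proposition~\ref{splitting}. The
preimage in $H$ of a complement maps onto $Q$ and meets $E_1$ in the
closed subgroup $N$. By minimality of $H$ we have $N=A$. So every
neighbourhood of $u$ is dense in $A$, and by translation so is every
non-empty open set.
\end{proof}

We now turn this into a mixing property in the usual topology, following
the method of~\cite{EGS} and~\cite[Chapter~X]{Glasner}.

\begin{Prop}\label{mixing}
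There are non-empty sets $P_q\subseteq T_q$, for $q\in Q$, with the
following property. Let $p\in P_q$, and let $U,V\subseteq\beta G$ be open
sets meeting $P_r$ and $P_{qr}$ respectively. Then
\begin{equation}\label{hitting}
\{w\in G\mid w(U\cap P_r)\cap V\neq\emptyset\}\in p.
\end{equation}
\end{Prop}
\begin{proof}
Take $H$ as in Proposition~\ref{irreducible} and put $A=H_1$. The group
$A$ acts on the right of the compact space $\ov A\subseteq T_1$. Let $X$
be a minimal non-empty closed invariant subset, and pick $x_0\in X$. By
Proposition~\ref{tau} we have $ux_0\in A$. The point $v=x_0(ux_0)\inv$
then lies in $X$ and satisfies $uv=u$. Put $P_q=vH_q$.

Let $p,U,V$ be as in the statement, and let $D=\{d\in H_r\mid vd\in U\}$.
We claim that $H_r\subseteq\cl D$. Fix $h\in D$. The set
$U'=\{x\in X\mid xh\in U\}$ is open in $X$ and contains $v$. By
minimality and compactness, $X=U'a_1\cup\dots\cup U'a_n$ for some
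$a_1,\ldots,a_n\in A$. If $a\in A$, then $va\in U'a_i$ for some $i$, and
so $aa_i\inv h\in D$. Thus
\[A=Dh\inv a_1\cup\dots\cup Dh\inv a_n.\]
By Proposition~\ref{irreducible}, $A$ is not a finite union of proper
relatively $\tau$-closed subsets. Hence some $Dh\inv a_i$ is $\tau$-dense
in $A$. Translating, we get $H_r=Ah\subseteq\cl D$, as claimed.

Write $p=vg$ with $g\in H_q$, and note that $p\in L$. Since
$P_{qr}=pH_r$, there is $b\in H_r$ with $pb\in V$. By the claim,
$(p,pb)\in\Delta_b\subseteq R_D$. Let $W$ be any member of $p$. The
neighbourhood $\ov W\times V$ of $(p,pb)$ contains a point $(x,xd)$ with
$x\in L$ and $d\in D$. Now $xv=xuv=xu=x$, so $x(vd)\in V$. Right
translation by $vd$ is continuous and $x\in\ov W$, so there is $w\in W$
with $w(vd)\in V$. As $vd\in U\cap P_r$, the set in \eqref{hitting} meets
$W$. A set that meets every member of an ultrafilter belongs to it, and
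\eqref{hitting} follows.
\end{proof}

We can now construct $T'$. Let $\chi\in2^G$ be the characteristic
function of $S$, and put
\[Y_r=\ov{P_r\chi}\subseteq 2^G,\qquad\Omega=\prod_{r\in Q}Y_r.\]
Since $S\subseteq\pi\inv(q_0)$, every point of $Y_r$ vanishes outside the
countable set $\pi\inv(q_0r\inv)$. So each $Y_r$ is compact and
metrizable, and Martin's axiom applies to $\Omega$. For
$z=(z_r)\in\Omega$ define
\[T_q(z)=\{p\in T_q\mid p\chi=z_q\text{ and }pz_r=z_{qr}
\text{ for all }r\in Q\}.\]
Each $T_q(z)$ is an intersection of at most $\kappa$ clopen sets. If
$p\in T_q(z)$ and $p'\in T_{q'}(z)$, then $pp'\chi=pz_{q'}=z_{qq'}$ and
$pp'z_r=z_{qq'r}$, so $pp'\in T_{qq'}(z)$. By \eqref{membership}, a
member of $T_{q_0}(z)$ contains $S$ if and only if $z_{q_0}(1)=1$. Hence
$T'=T(z)$ is as required, provided that $z$ can be chosen so that every
$T_q(z)$ is non-empty.

For each $q$ write $T_q=\bigcap_{W\in\mathcal W_q}\ov W$, where
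$\mathcal W_q$ is a family of at most $\kappa$ subsets of $\pi\inv(q)$
closed under finite intersections. For $J\subseteq G$, let $\equiv_J$
denote agreement on $J$ of points of $2^G$. Given $q\in Q$,
$W\in\mathcal W_q$ and finite sets $F\subseteq Q$ and $J\subseteq G$, let
$O(q,W,F,J)$ be the set of all $z\in\Omega$ for which
\begin{equation}\label{witnesses}
\{w\in W\mid w\chi\equiv_Jz_q\text{ and }wz_r\equiv_Jz_{qr}
\text{ for all }r\in F\}
\end{equation}
is non-empty.

\begin{Prop}\label{dense}
Each set $O(q,W,F,J)$ is open and dense in $\Omega$.
\end{Prop}
\begin{proof}
For fixed $w$, the conditions in \eqref{witnesses} define a clopen set of
points $z$. This proves openness.

Let $\prod_rU_r$ be a non-empty basic open subset of $\Omega$. After
shrinking it, we may assume that for each $r\in F\cup qF\cup\{q\}$ all
points of $U_r$ have the same restriction to $J$. Let $V_r$ be the clopen
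set of all points of $2^G$ with this restriction. Since $P_q\chi$ is
dense in $Y_q$, there is $p\in P_q$ with $p\chi\in U_q$. The ultrafilter
$p$ contains each of the finitely many sets
\[W,\qquad\{w\mid w\chi\in V_q\},\qquad
\{w\mid wU_r\cap V_{qr}\neq\emptyset\}\quad(r\in F).\]
It contains the first because $p\in T_q$, and the second because
$p\chi\in V_q$. For the others, write $U_r=Y_r\cap\tilde U_r$ with
$\tilde U_r$ open in $2^G$. Then apply Proposition~\ref{mixing} to the
preimages of $\tilde U_r$ and $V_{qr}$ under the continuous
$G$-equivariant map $x\mapsto x\chi$ from $\beta G$ to $2^G$. These
preimages meet $P_r$ and $P_{qr}$ by the definition of $Y_r$ and
$Y_{qr}$.

Choose $w$ lying in all these sets. For $r\in F$ choose $z_r\in U_r$ with
$wz_r\in V_{qr}$, and for $r\notin F$ choose any $z_r\in U_r$. Then
$z_q\in V_q$, and $z_{qr}\in V_{qr}$ for all $r\in F$. So $w$ belongs to
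the set \eqref{witnesses}, and $z\in O(q,W,F,J)\cap\prod_rU_r$.
\end{proof}

There are at most $\kappa<\cont$ sets $O(q,W,F,J)$, so by Martin's axiom
they have a common point $z$. Fix $q\in Q$. As $W$, $F$ and $J$ vary, the
sets \eqref{witnesses} are non-empty and downward directed, so some
ultrafilter $p$ contains all of them. Then $p\in T_q$, $p\chi=z_q$ and
$pz_r=z_{qr}$ for every $r\in Q$. That is, $p\in T_q(z)$.
Lemma~\ref{mainlemma} follows, and with it Theorem~\ref{Theorem1}.\qed

\end{document}
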